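\documentclass[12pt,reqno]{amsart}
\usepackage{fullpage}
\usepackage{times}
\usepackage{amssymb,amsthm,url}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newenvironment{poc}{\begin{proof}[Proof of claim]}{\end{proof}}

\title{An inverse theorem for the larger sieve in higher dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We describe the sets $A\subseteq[N]^d$ that occupy at most $Kp^k$ residue classes modulo many primes $p$. Every such set lies in the union of a $k$-dimensional algebraic set of bounded degree and $N^\eps$ varieties of smaller dimension and bounded degree. The first piece is absent when $K$ is small. No lower bound on $|A|$ is assumed, no point is left out, and the primes may depend on the point. This strengthens the inverse sieve theorems of Helfgott--Venkatesh and Walsh, and extends them to sieves of small positive density. We also prove a form of Gallagher's larger sieve in every dimension, and deduce inverse theorems for subsets of $\Z^d$ whose reductions have additive structure.
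\end{abstract}

\maketitle

\section{Introduction}

For $A\subseteq\Z^d$ and a prime $p$, write $A_p$ for the image of $A$ in $\F_p^d$. Gallagher's larger sieve \cite{Ga} shows that a set $A\subseteq[N]$ with $|A_p|\le\alpha p+O(1)$ for all $p$ has $O(N^\alpha)$ elements. For $d\ge2$ a set can occupy very few classes and still be large, since it can lie on a hypersurface. The inverse sieve problem asks whether algebraic structure is the only possible explanation.

Helfgott and Venkatesh \cite{HV} gave the first positive answer. They showed that if $A\subseteq[N]^2$ and $|A_p|\ll p$ for all $p$, then either $|A|\ll N^\eps$ or a curve of bounded degree contains $(1-\eps)|A|$ points of $A$. Walsh \cite{W1} treated sets $A\subseteq[N]^d$ with $|A_p|\ll p^k$ for an integer $k<d$. He showed that either $|A|\ll N^{k-1+\eps}$ or a hypersurface of bounded degree contains $(1-\eps)|A|$ points of $A$; see \cite{MPS} for global fields. In \cite{W2} he allowed any real exponent $\kappa<d$ and removed the alternative that $A$ is small, at the price of a hypersurface of degree $O((\log N)^{\kappa/(d-\kappa)})$.

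These theorems leave three gaps. They find no structure of bounded degree in sets with fewer than $N^{k-1+\eps}$ points. They do not describe the remaining $\eps|A|$ points. Finally, they require the density of $A_p$ to decay like a power of $p$, whereas Gallagher's sieve works at constant density.

More is known in dimension one when the sets $A_p$ have additive structure. Green and Harper \cite{GH} improved the large sieve under such hypotheses. Croot, Mao and Yip \cite{CMY} showed that the integers up to $N$ lying in a prescribed arithmetic progression of length $p^{1/2-\eps}$ modulo each prime $p\in[y,2y]$ form an arithmetic progression, once $y$ exceeds a power of $\log N$. They obtained weaker conclusions for longer progressions, and pointed out the need for theorems in which a set lies only mostly in the prescribed classes. For recent work on general sets in dimension one, see \cite{CMPY}.

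In Section~\ref{sec:main} we state a structure theorem that closes the first two gaps, and the third for small densities. In Section~\ref{sec:ext} we turn to additive structure in all dimensions.

\subsection{Main results}\label{sec:main}
A \emph{variety} will mean an algebraic subset of $\CC^d$ that is defined and irreducible over $\Q$. The degree of an algebraic set is the sum of the degrees of its irreducible components over $\CC$.

\begin{theorem}\label{thm:main}
Let $1\le k\le d$ be integers, let $K>0$, and let $\delta,\rho\in(0,1]$. Let $N>N_0(d,K,\delta,\rho)$ and $y=N^\delta$. For each prime $p\le y$ let $R_p\subseteq\F_p^d$ be any set with $|R_p|\le Kp^k$, and let $A$ consist of all $x\in[N]^d$ such that
\begin{equation}\label{eq:sifted}
\sum_{\substack{p\le y\\ x\bmod p\,\in R_p}}\frac{\log p}{p}\ \ge\ \rho\sum_{p\le y}\frac{\log p}{p}.
\end{equation}
Then
\[
A\subseteq Z\cup W_1\cup\dots\cup W_m,\qquad m\le y^{2d^2},
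\]
where each $W_i$ is a variety of dimension $k-1$ and degree $O_{d,\delta}(1)$, and $Z$ is a possibly empty union of varieties of dimension $k$ with
\[
\deg Z\le K\delta^{-k}\rho^{-k-1}.
\]
\end{theorem}

Each point needs to satisfy only a proportion $\rho$ of the congruence conditions, and different points may use different primes. For example, suppose that for each $p\le y$ at least $\tau|S|$ points of a set $S\subseteq[N]^d$ reduce into $R_p$. By averaging, at least $\tau|S|/2$ points of $S$ then satisfy \eqref{eq:sifted} with $\rho=\tau/2$.

Under the usual hypothesis, the theorem takes the following form.

\begin{corollary}\label{cor:main}
Let $1\le k\le d$, $K>0$, $\eps\in(0,1)$ and $N>N_0(d,K,\eps)$. Suppose $A\subseteq[N]^d$ satisfies $|A_p|\le Kp^k$ for all primes $\log N\le p\le N^\eps$. Then $A$ is covered by a union $Z$ of $k$-dimensional varieties with $\deg Z\le K(2d^2/\eps)^k$, together with at most $N^\eps$ varieties of dimension $k-1$ and degree $O_{d,\eps}(1)$. In particular, $Z$ is empty if $K<(\eps/2d^2)^k$.
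\end{corollary}

The varieties of dimension $k-1$ contain $O(N^{k-1+\eps})$ points of $[N]^d$ in total. Thus the corollary implies the statements quoted above from \cite{HV,W1}. It replaces the hypersurface by a set of the correct dimension, and it says what the small sets and the exceptional points are. The case $k=d$ is a sieve of positive density: \emph{a set that occupies a sufficiently small constant proportion of $\F_p^d$ for these primes is covered by $N^\eps$ hypersurfaces of bounded degree.}

Section~\ref{sec:remarks} shows that Theorem~\ref{thm:main} has a converse, that the order $K\delta^{-k}$ of the degree is optimal, and that $m$ must be allowed to be a power of $y$.

Our next result applies at every density below $1$. For a finite subset $S$ of an affine space over a field, let $\omega(S)$ be the least degree of a nonzero polynomial vanishing on $S$. In dimension one, $\omega(S)=|S|$.

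\begin{theorem}\label{thm:sieve}
Let $A\subseteq[N]^d$ be nonempty and let $\mathcal P$ be a finite set of primes. Each of the following inequalities holds whenever its denominator is positive:
\begin{align}
\omega(A)&\le\frac{3d\sum_{p\in\mathcal P}\log p}{\sum_{p\in\mathcal P}|A_p|^{-1/d}\log p-\log N},\label{eq:sieve1}\\[1ex]
\omega(A)&\le\frac{3d\sum_{p\in\mathcal P}\log p}{\sum_{p\in\mathcal P}\omega(A_p)^{-1}\log p-d\log N}.\label{eq:sieve2}
\end{align}
\end{theorem}

For $d=1$ both are forms of Gallagher's inequality. Other extensions of it, for counting points in higher dimensions, were given by Zywina \cite{Zy} and Letendre \cite{Le}.

\begin{corollary}\label{cor:dense}
Let $\alpha\in(0,1)$, $C\ge0$ and $N\ge3$. Suppose $A\subseteq[N]^d$ satisfies $|A_p|\le\alpha p^d+Cp^{d-1}$ for every prime $p$. Then
\[
\omega(A)\ll_{d,\alpha,C}N^{\alpha^{1/d}}.
\]
Moreover, $A$ is covered by $O_{d,\alpha,C}\big(N^{d\alpha^{1/d}}(\log N)^{d+1}\big)$ hypersurfaces of degree $O_d(\alpha^{1/d-1})$.
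\end{corollary}

The bound on $\omega(A)$ is attained when $\alpha=2^{-d}$. The covering statement has content when $\alpha<d^{-d}$.

The proofs use the determinant method of Bombieri and Pila \cite{BP}, in the $p$-adic form due to Heath-Brown \cite{HB}. The idea of letting many primes divide one interpolation determinant is due to Helfgott and Venkatesh \cite{HV} and to Salberger \cite{Sa}, and \eqref{eq:sieve1} follows quickly from that idea. To reach constant density, we let the degree of the interpolating polynomials be a power of $N$. We then replace the resulting hypersurface of large degree by few hypersurfaces of bounded degree, and repeat in lower dimensions. One last determinant bounds the total degree of the varieties on which this descent stops.

\subsection{Other extensions}\label{sec:ext}
When the sets $A_p$ have additive structure, the varieties can be taken to be parallel linear spaces. Write $hA$ for the $h$-fold sumset of $A$. A \emph{projection of rank $j$} will mean a surjective homomorphism $\pi:\Z^d\to\Z^j$ with $1\le j\le d$.

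\begin{theorem}\label{thm:additive}
Let $\alpha\in(0,1)$ and $C\ge0$, and let $A\subseteq[N]^d$ be nonempty.
\begin{enumerate}
\item If $|(dA)_p|\le\alpha p^d+Cp^{d-1}$ for every prime $p$, then $|\pi(A)|\ll N^{j\alpha^{1/d}}$ for a projection $\pi$ of some rank $j$.
\item If for every prime $p$ some nonzero linear form maps $A_p$ into an arithmetic progression of length at most $\alpha p+C$, then $|\pi(A)|\ll N^{jd^2\alpha}$ for a projection $\pi$ of some rank $j$.
\end{enumerate}
The implied constants depend only on $d$, $\alpha$ and $C$.
\end{theorem}

In the setting of \cite{CMY}, we can also describe $\pi(A)$. The next theorem holds in all dimensions and for all exponents $\theta<1$, with no lower bound on $|A|$. A generalized arithmetic progression (GAP) of rank $r$ is a sum of $r$ arithmetic progressions.

\begin{theorem}\label{thm:GAP}
Let $\theta\in(0,1)$, $\eps\in(0,1-\theta)$, $N>N_0(d,\theta,\eps)$ and $(\log N)^{2/\eps}\le y\le N$. Let $A\subseteq[N]^d$ be nonempty. Suppose that for each prime $p\in[y,2y]$ some nonzero linear form maps $A_p$ into an arithmetic progression of length at most $p^\theta$. Then there are a projection $\pi$ of some rank $j$ and a GAP $Q\supseteq\pi(A)$ of rank $r$ such that
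\[
j\le r\le j+\frac{j\theta}{1-\theta-\eps},\qquad |Q|\ll_{d,\theta,\eps}y^{j\theta-(r-j)(1-\theta-\eps)}.
\]
\end{theorem}

Both theorems can be applied after replacing each point by the vector of its nonconstant monomials of degree at most $s$, and $N$ by $N^s$. For instance, suppose that for each $p\in[y,2y]$ some nonconstant polynomial of degree at most $s$ maps $A_p$ into a progression of length $p^\theta$. Then a single nonconstant integer polynomial of degree at most $s$ maps $A$ into a GAP of bounded rank and size $y^{O(1)}$.

\subsection{Future directions and questions}
\begin{enumerate}
\item Our results do not settle the inverse large sieve conjectures of \cite{HV,GH}. Those concern the range in which $k=d$, the density $K<1$ is fixed and $\delta$ is small. There Theorem~\ref{thm:main} allows $Z$ to be the whole space. In particular, for $d=1$ it gives nothing beyond Gallagher's method.
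\item The proof gives $m\le y^{k+(k+1)+\dots+d+o(1)}$. Can the exponent be made independent of $d$, as the bound for $\deg Z$ is?
\item Theorem~\ref{thm:GAP} is a containment. Is there an exact description of the sifted set, as there is in \cite{CMY} for $d=1$ and $\theta<1/2$?
\end{enumerate}

\medskip
\textbf{Notation.} We write $[N]=\{1,\dots,N\}$, and $p,q$ denote primes. The exponent of $p$ in an integer $n$ is $v_p(n)$. The notations $X\ll Y$ and $X=O(Y)$ mean that $|X|\le CY$ for a constant $C$. Unless subscripts say otherwise, $C$ may depend on the fixed parameters of the statement under discussion. We freely use the estimates $\sum_{p\le y}\log p\sim y$ and $\sum_{p\le y}(\log p)/p=\log y+O(1)$.

\textbf{Organization of the paper.} Section~\ref{sec:prelim} collects the tools, and Section~\ref{sec:remarks} discusses sharpness. Theorem~\ref{thm:sieve} and Corollary~\ref{cor:dense} are proved in Section~\ref{sec:sieve}. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are proved in Section~\ref{sec:proof}, and Theorems~\ref{thm:additive} and~\ref{thm:GAP} in Section~\ref{sec:additive}.

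\section{Preliminaries}\label{sec:prelim}

We need three standard facts about degrees; see Heintz \cite{He}.

\begin{lemma}\label{lem:degree}
\leavevmode
\begin{enumerate}
\item Let $V$ be a variety of dimension $e\ge1$, and let $G$ be a rational polynomial that does not vanish identically on $V$. Then $V\cap\{G=0\}$ is a possibly empty union of varieties of dimension $e-1$, and has degree at most $\deg V\cdot\deg G$.
\item The Zariski closure of the image of an algebraic set $W$ under a linear map has degree at most $\deg W$.
\item An algebraic set $W$ is the common zero set of polynomials of degree at most $\deg W$.
\end{enumerate}
\end{lemma}

The next lemma is the classical projection onto a hypersurface, with a bound on the coefficients.

\begin{lemma}\label{lem:projection}
Let $Z\subseteq\CC^d$ be a union of varieties of dimension $k\ge1$, with $\deg Z=\Delta\ge1$. There is a linear map $\lambda:\CC^d\to\CC^{k+1}$ with coefficients in $\{0,1,\dots,\Delta^2\}$ such that $\lambda(Z)$ is the zero set of a squarefree polynomial $F\in\Q[x_1,\dots,x_{k+1}]$ of degree $\Delta$ in which the monomial $x_{k+1}^\Delta$ occurs.
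\end{lemma}

\begin{proof}
Given at most $\Delta^2$ nonzero vectors in $\CC^d$, some linear form with coefficients in $\{0,\dots,\Delta^2\}$ vanishes at none of them. This is because a nonzero polynomial of degree at most $\Delta^2$ cannot vanish on all of $\{0,\dots,\Delta^2\}^d$.

Let $Y_0\subseteq\mathbb P^{d-1}$ be the part at infinity of the projective closure of $Z$. It has dimension $k-1$ and degree at most $\Delta$. For $i=1,\dots,k$, choose a form $\lambda_i$ as above that vanishes identically on no component of $Y_{i-1}$ over $\CC$, and put $Y_i=Y_{i-1}\cap\{\lambda_i=0\}$. This is possible because, by B\'ezout's theorem, there are at most $\Delta$ components at each step. Then $Y_k$ is empty. Hence $(\lambda_1,\dots,\lambda_k):Z\to\CC^k$ is a finite map whose general fibre has exactly $\Delta$ points. Choose $\lambda_{k+1}$ to be injective on one such fibre, and let $\lambda=(\lambda_1,\dots,\lambda_{k+1})$.

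The map $\lambda$ is finite on $Z$, so $\lambda(Z)$ is a hypersurface defined over $\Q$. Its degree is at most $\Delta$ by Lemma~\ref{lem:degree}(2). Some line in the direction of the last coordinate meets it in exactly $\Delta$ points. Its squarefree equation therefore has degree $\Delta$ and contains $x_{k+1}^\Delta$.
\end{proof}

Call a set $X\subseteq\Z^n$ a \emph{$k$-cluster at $p$} if its points are all congruent modulo $p$ and one of the following holds:
\begin{itemize}
\item $n=k$;
\item $n=k+1$, and some integer polynomial $G$ vanishes on $X$ and has a first partial derivative that is nonzero modulo $p$ on $X$.
\end{itemize}
The following local estimate is due in substance to Heath-Brown \cite{HB} and Salberger \cite{Sa}. We include the proof.

\begin{lemma}\label{lem:local}
Let $M$ be a square matrix whose rows are indexed by distinct integer points and whose columns list the values of integer polynomials at those points. Suppose that $u$ of the points can be partitioned into at most $\nu$ sets, each a $k$-cluster at $p$. Then
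\[
v_p(\det M)\ge\frac{k}{k+1}\Big(\frac{k!}{\nu}\Big)^{1/k}u^{1+1/k}-ku.
\]
\end{lemma}

\begin{proof}
Consider one cluster $X$, with $w$ points, and fix $\xi\in X$. Write $x'=(x_1,\dots,x_k)$. In the second case of the definition, we may assume that $a\,\partial_{k+1}G(\xi)\equiv1\pmod p$ for some integer $a$. Define integer polynomials in $x'$ by
\[
\phi_1=\xi_{k+1},\qquad \phi_{s+1}=\phi_s-aG(x',\phi_s).
\]
Taylor's formula and induction give $x_{k+1}\equiv\phi_s(x')\pmod{p^s}$ for all $x\in X$.

In either case, put $x'=\xi'+pz$. For each $s$, every integer polynomial then agrees on $X$ modulo $p^s$ with an expression $\sum_\mu c_\mu p^{|\mu|}z^\mu$, where $c_\mu\in\Z$. Take $s$ large, and expand any $w\times w$ minor with rows $X$ by multilinearity. Terms with a repeated monomial vanish. So the minor is divisible by $p^{t_1+\dots+t_w}$, where $t_1\le t_2\le\cdots$ are the degrees of the monomials in $k$ variables.

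Since $i\le\binom{t_i+k}{k}\le(t_i+k)^k/k!$, we have
\[
t_1+\dots+t_w\ge\sum_{i=1}^w\big((k!\,i)^{1/k}-k\big)\ge\frac{k}{k+1}(k!)^{1/k}w^{1+1/k}-kw.
\]
By Laplace expansion, the contributions of disjoint clusters add. The lemma follows from the convexity of $w\mapsto w^{1+1/k}$.
\end{proof}

We will also use the fact that, among the $\binom{D+k}{k}\ge D^k/k!$ monomials of degree at most $D$ in $k$ variables, each variable has average exponent $D/(k+1)$. This follows from symmetry after homogenizing.

The last two lemmas are needed only in Section~\ref{sec:additive}. The first is Philippon's zero estimate \cite{Ph} for the additive group.

\begin{lemma}[{\cite[Theorem 5.1]{Wd}}]\label{lem:zero}
Let $\Sigma\subseteq\CC^d$ be a finite set containing $0$. If a nonzero polynomial of degree at most $D$ vanishes on the sumset $d\Sigma$, then there is a linear subspace $H\ne\CC^d$ such that $\Sigma$ meets at most $D^{d-\dim H}$ cosets of $H$.
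\end{lemma}

\begin{lemma}[{Nguyen--Vu \cite[Theorem 3.2]{NV}}]\label{lem:NV}
Let $\gamma>0$, and let $X$ be a finite subset of a torsion-free abelian group with $0\in X$. If $|hX|\le h^\gamma|X|$ for some integer $h\ge2$, then $X$ is contained in a GAP of rank $r=O_\gamma(1)$ and size $O_\gamma(h^{-r}|hX|)$.
\end{lemma}

\section{Five remarks on sharpness}\label{sec:remarks}

\subsection{Theorem~\ref{thm:main} has a converse}
Let $S$ be a set of integer points on a variety $V$ of dimension $e$. By Chardin's bound for the Hilbert function \cite{Ch}, the monomials of degree at most $dp$ span a space of functions on $S$ of dimension at most $\binom{dp+e}{e}\deg V$. Modulo $p$, they span all functions on $S_p$. Rank cannot increase under reduction, so $|S_p|\ll_d p^e\deg V$.

Hence any set covered as in Theorem~\ref{thm:main} has $|A_p|\ll p^k+mp^{k-1}\ll p^k$ for all $p\ge y^{2d^2}$. If $4d^2\delta\le1$, its points satisfy \eqref{eq:sifted} again, with $4d^2\delta$ in place of $\delta$, with $\rho=1/3$, and with a new constant $K$.

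\subsection{The degree of $Z$ has the optimal order}
Let $d=k+1$, let $K\ge1$ and $s\ge2$ be integers, and put $T=\lfloor N^{1/s}\rfloor$. For large $N$, the set
\[
A=\big\{(t_1^s,\dots,t_k^s,\ t_1+\dots+t_k+i):\ t\in[T]^k,\ i\in[K]\big\}
\]
lies in $[N]^d$ and has $|A_p|\le Kp^k$ for every $p$. For fixed $i$, the parametrization sweeps out an irreducible hypersurface $V_i$. These hypersurfaces are distinct. Each has degree at least $s^k$, since a general line in the direction of the last coordinate meets it in $s^k$ points.

By Lemma~\ref{lem:degree}(3) and the Schwartz--Zippel lemma, an algebraic set of bounded degree that does not contain $V_i$ contains $O(T^{k-1})$ of the $T^k$ points with index $i$. If $2d^2\delta<1/s$, it follows that $Z$ must contain every $V_i$. For small $\delta$, the largest admissible $s$ gives $\deg Z\gg_d K\delta^{-k}$.

\subsection{The number of varieties $W_i$ can be a power of $y$}
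Let $d=k$ and $A=[\lfloor y^{1/3}\rfloor]\times[N]^{k-1}$. For any fixed $K>0$ and large $N$, we have $|A_p|\le Kp^k$ whenever $p\ge y^{1/2}$. Thus \eqref{eq:sifted} holds with $\rho=1/3$. If $K$ is small, then $Z$ is empty. Each $W_i$ contains $O(N^{k-1})$ points of $A$, so $m\gg y^{1/3}$.

\subsection{The exponent $\alpha^{1/d}$ is attained}
Let $A=S^d$, where $S$ is the set of squares in $[N]$. Then $|A_p|\le2^{-d}p^d+O(p^{d-1})$. No nonzero polynomial of degree less than $|S|$ vanishes on $S^d$, so $\omega(A)=\lfloor N^{1/2}\rfloor$. This matches Corollary~\ref{cor:dense}.

\subsection{Progressions of the size in Theorem~\ref{thm:GAP} occur}
Let $d\le r<d/(1-\theta)$, and let $v_1,\dots,v_r\in\Z^d$ have positive entries. For each large $p$, the pigeonhole principle gives a nonzero linear form on $\F_p^d$ whose values at all the $v_i$ have representatives of size $O(p^{1-d/r})$. If $c>0$ is small and $p\in[y,2y]$, this form maps
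\[
\big\{n_1v_1+\dots+n_rv_r:\ 1\le n_i\le cy^{\theta-1+d/r}\big\}
\]
into an interval of length at most $p^\theta$. When $N$ is a large power of $y$, we can choose the $v_i$ so that these sums are distinct and lie in $[N]^d$. The set then has $\gg y^{d\theta-(r-d)(1-\theta)}$ elements.

\section{The larger sieve: proof of Theorem~\ref{thm:sieve} and Corollary~\ref{cor:dense}}\label{sec:sieve}

\begin{proof}[Proof of Theorem~\ref{thm:sieve}]
Put $\Lambda=\sum_{p\in\mathcal P}\log p$ and $D=\omega(A)-1$. Both denominators are at most $\Lambda$, so we may assume $D\ge3d$.

The $n=\binom{D+d}{d}$ monomials of degree at most $D$ are linearly independent on $A$. Hence there are $n$ points of $A$ at which the matrix $M$ of their values is nonsingular. Translating all the points by $(-N/2,\dots,-N/2)$ multiplies $M$ by a unitriangular matrix. Hadamard's inequality therefore gives
\begin{equation}\label{eq:upper}
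1\le|\det M|\le n^{n/2}(N/2)^{dnD/(d+1)}\le N^{dnD/(d+1)}.
\end{equation}
The last step uses $n\le2^{2dD/(d+1)}$. This is clear for $d=1$, and follows from $n\le2^{D+d}\le2^{4D/3}$ for $d\ge2$.

For $p\in\mathcal P$, the points fall into at most $|A_p|$ residue classes, each of which is a $d$-cluster. Since $d!\,n\ge D^d$, Lemma~\ref{lem:local} gives
\begin{equation}\label{eq:v1}
v_p(\det M)\ge\frac{dnD}{d+1}\Big(|A_p|^{-1/d}-\frac{d+1}{D}\Big).
\end{equation}

For a second estimate, let $\ell=\omega(A_p)$. Choose an integer polynomial $g$ of degree $\ell$ whose reduction is nonzero and vanishes on $A_p$. Let $U_s$ be the space of multiples of $g^s$ of degree at most $D$ in $\F_p[x_1,\dots,x_d]$. Choose a basis of $U_0$ adapted to the filtration $U_0\supseteq U_1\supseteq\cdots$. Lift each basis element in $U_s\setminus U_{s+1}$ to a multiple of $g^s$ in $\Z[x_1,\dots,x_d]$ of degree at most $D$. The values of this lift on $A$ are divisible by $p^s$. The matrix expressing the lifts in terms of monomials has determinant prime to $p$. Also, $\dim U_s$ is the number of monomials $x^\mu$ of degree at most $D$ with $\mu_1\ge s\ell$. Hence
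\begin{equation}\label{eq:v2}
v_p(\det M)\ge\sum_{s\ge1}\dim U_s=\sum_{|\mu|\le D}\Big\lfloor\frac{\mu_1}{\ell}\Big\rfloor\ge\frac{nD}{d+1}\Big(\frac1{\omega(A_p)}-\frac{d+1}{D}\Big).
\end{equation}

Multiply \eqref{eq:v1} or \eqref{eq:v2} by $\log p$, sum over $\mathcal P$, and compare with \eqref{eq:upper}. If $\Gamma>0$ is the corresponding denominator in the theorem, we obtain $D\le(d+1)\Lambda/\Gamma$. As $\Lambda/\Gamma\ge1$, this gives $\omega(A)=D+1\le3d\Lambda/\Gamma$.
\end{proof}

The next proposition replaces one hypersurface of large degree by few hypersurfaces of bounded degree. The comparison of multiplicities with multiplicities modulo a prime is in the spirit of \cite{Sa,BCK}.

\begin{prop}\label{prop:cover}
Let $N\ge3$, $\eta\in(0,1]$ and $A\subseteq[N]^d$. Then $A$ is covered by the zero sets of
\[
O_d\big((\omega(A)\log N+N^\eta)^d\log N\big)
\]
nonzero integer polynomials, each of degree $O_d(\eta^{1-d})$.
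\end{prop}

\begin{proof}
For $d=1$ we have $|A|=\omega(A)$, and there is nothing to prove. Assume that $d\ge2$ and $D=\omega(A)\ge1$. All implied constants in this proof depend only on $d$.

We first find an equation for $A$ with small coefficients. Let $D'=2dD$. The multiples of a polynomial of degree $D$ vanishing on $A$ give a space of polynomials of degree at most $D'$ whose dimension is
\[
\binom{D'-D+d}{d}\ge\Big(1-\frac1{2d}\Big)^d\binom{D'+d}{d}\ge\frac12\binom{D'+d}{d}.
\]
So vanishing on $A$ is equivalent to a linear system in $\binom{D'+d}{d}$ unknowns, with at most half as many equations and with integer entries at most $N^{D'}$. By Siegel's lemma \cite[Lemma D.4.1]{HS}, some nonzero integer polynomial $F$ of degree at most $D'$ vanishes on $A$ and has coefficients of size $N^{O(D)}$.

Write $F^{[\beta]}=\partial^\beta F/\beta!$, which is an integer polynomial. For $x\in A$, let $\mu(x)\ge1$ be the least $|\beta|$ with $F^{[\beta]}(x)\ne0$. Call $x$ \emph{regular at $q$} if $q\nmid F^{[\beta]}(x)$ for some $\beta$ with $|\beta|=\mu(x)$. Put
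\[
Y=C_1D\log N+N^\eta,
\]
where $C_1$ is large in terms of $d$. Since $|F^{[\beta]}(x)|\le N^{O(D)}$, each $x\in A$ fails to be regular at only $O(D\log N/\log Y)$ primes $q\in(Y,2Y]$. It is therefore regular at half or more of these primes. By averaging, every subset of $A$ has a prime in this range at which at least half of its points are regular. Iterating, we find $O(\log N)$ such primes with the property that each point of $A$ is regular at one of them.

Fix one of these primes $q$ and a residue class modulo $q$. Let $X$ be the set of points of $A$ in this class that are regular at $q$. There are $O(Y^d\log N)$ such sets in all, so it suffices to place each nonempty $X$ on one hypersurface of degree $O(\eta^{1-d})$.

For $x\in X$, the number $\mu(x)$ is the least $|\beta|$ with $q\nmid F^{[\beta]}(x)$. This depends only on the residue class, so $\mu$ is constant on $X$. Choose $\beta$ of this order with $q\nmid F^{[\beta]}(x)$ on $X$, and an index $i$ with $\beta_i\ge1$. Let $G=F^{[\beta-e_i]}$, where $e_i$ is the $i$th unit vector. Then $G$ vanishes on $X$. Also $\partial_iG=\beta_iF^{[\beta]}$ is nonzero modulo $q$ on $X$, because $\beta_i\le D'<q$. Thus $X$ is a $(d-1)$-cluster at $q$.

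Let $E=\lceil C_2\eta^{1-d}\rceil$ and $n=\binom{E+d}{d}$. Let $M$ be the matrix of the monomials of degree at most $E$ at any $n$ points of $X$. If $\det M\ne0$, then Lemma~\ref{lem:local} and the bound $|\det M|\le n!\,N^{En}$ give
\[
n\Big(\frac12n^{1/(d-1)}-d\Big)\eta\log N\le\log|\det M|\ll nE\log N.
\]
Since $n^{1/(d-1)}\gg E\cdot E^{1/(d-1)}$, this is false when $C_2$ is large in terms of $d$. The monomials of degree at most $E$ are therefore linearly dependent on $X$, as required.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:dense}]
We may assume that $A$ is nonempty. The hypothesis gives $|A_p|^{-1/d}\ge\alpha^{-1/d}p^{-1}-O(p^{-2})$. Apply \eqref{eq:sieve1} with the primes up to $C_1N^{\alpha^{1/d}}$. If $C_1$ is large, the denominator is at least $1$, so $\omega(A)\ll N^{\alpha^{1/d}}$. Now apply Proposition~\ref{prop:cover} with $\eta=\alpha^{1/d}$.
\end{proof}

\section{Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}}\label{sec:proof}

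Throughout this section, $y=N^\delta$ and $D=\lceil y\rceil$. Call a set $B$ of integer points \emph{$(K,k,\rho)$-sifted} if there are sets $R_p$ of at most $Kp^k$ residue classes such that every $x\in B$ satisfies \eqref{eq:sifted}. This property passes to subsets and to images under integer linear maps.

\subsection{The sieve on a hypersurface}

\begin{prop}\label{prop:hyper}
Fix integers $k,\Delta\ge1$ and real numbers $K>0$, $C\ge1$ and $\delta,\rho\in(0,1]$, and let $N$ be large in terms of these. Let $F\in\Q[x_1,\dots,x_{k+1}]$ be a squarefree polynomial of degree $\Delta$ in which $x_{k+1}^\Delta$ occurs. Let $B\subseteq[-CN,CN]^{k+1}$ be a $(K,k,\rho)$-sifted set of integer zeros of $F$. Suppose that every rational polynomial of degree at most $D+2\Delta$ that vanishes on $B$ is divisible by $F$. Then
\[
\Delta\le K\delta^{-k}\rho^{-k-1}.
\]
\end{prop}

\begin{proof}
The polynomials of degree at most $\Delta$ that vanish on $B$ are the scalar multiples of $F$. They form the kernel of an integer matrix with $O(1)$ columns and entries of size $N^{O(1)}$. By Cramer's rule, we may scale $F$ to have integer coefficients of size $N^{O(1)}$.

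Put $F'=\partial_{k+1}F$ and $B'=\{x\in B:F'(x)\ne0\}$. Every irreducible factor of $F$ involves $x_{k+1}$, and $F$ is squarefree, so $F$ and $F'$ are coprime over $\Q$. Consider the $n=\Delta\binom{D+k}{k}$ monomials
\begin{equation}\label{eq:monomials}
x_1^{\mu_1}\cdots x_k^{\mu_k}x_{k+1}^{i},\qquad \mu_1+\dots+\mu_k\le D,\quad 0\le i<\Delta.
\end{equation}
They are linearly independent on $B'$. Indeed, if a rational combination $G$ of them vanishes on $B'$, then $GF'$ vanishes on $B$ and has degree at most $D+2\Delta$. Thus $F$ divides $GF'$, and hence divides $G$. Comparing degrees in $x_{k+1}$ gives $G=0$.

Choose $n$ points of $B'$ at which the matrix $M$ of the monomials \eqref{eq:monomials} is nonsingular. The average degree of these monomials is at most $kD/(k+1)+\Delta$, so
\begin{equation}\label{eq:upper2}
\log|\det M|\le\log n!+n\Big(\frac{kD}{k+1}+\Delta\Big)\log(CN)=(1+o(1))\frac{knD}{k+1}\log N.
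\end{equation}

For $p\le y$, let $\rho_p$ be the proportion of the chosen points $x$ that reduce into $R_p$ and satisfy $p\nmid F'(x)$. Each $F'(x)$ is a nonzero integer of size $N^{O(1)}$. Splitting its prime divisors at $\log N$, we get $\sum_{p\mid F'(x)}(\log p)/p\ll\log\log N$. Averaging \eqref{eq:sifted} over the chosen points therefore gives
\[
\sum_{p\le y}\rho_p\frac{\log p}{p}\ge(\rho-o(1))\sum_{p\le y}\frac{\log p}{p}.
\]
By Jensen's inequality,
\begin{equation}\label{eq:jensen}
\sum_{p\le y}\rho_p^{1+1/k}\,\frac{\log p}{p}\ge\big(\rho^{1+1/k}-o(1)\big)\,\delta\log N.
\end{equation}

The $\rho_pn$ points counted at $p$ fall into at most $Kp^k$ residue classes. Those in one class form a $k$-cluster at $p$, with $G=F$. Since $k!\,n\ge\Delta D^k$, Lemma~\ref{lem:local} gives
\[
v_p(\det M)\ge\frac{knD}{k+1}\Big(\frac{\Delta}{K}\Big)^{1/k}\frac{\rho_p^{1+1/k}}{p}-kn.
\]
Multiply by $\log p$ and sum over $p\le y$. The terms $-kn$ contribute $O(nD)$ in total. Comparing with \eqref{eq:upper2} and using \eqref{eq:jensen}, we obtain
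\[
(\Delta/K)^{1/k}\rho^{1+1/k}\delta\le1+o(1).
\]
The left side is fixed, and the term $o(1)$ is uniform in $F$ and $B$. So the left side is at most $1$ once $N$ is large.
\end{proof}

\subsection{Descent on the dimension}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For each variety $V\subseteq\CC^d$ of dimension $e\ge1$, choose $e$ coordinates that are algebraically independent on $V$, and let $\pi_V:\CC^d\to\CC^e$ be the map onto these coordinates. Call $V$ \emph{poor} if
\[
\omega\big(\pi_V(A\cap V)\big)\le y\log N,
\]
and \emph{rich} otherwise.

\begin{claim}\label{claim:poor}
If $V$ is poor and has dimension $e$, then $A\cap V$ is covered by $O_{d,\delta}\big(y^e(\log N)^{2e+1}\deg V\big)$ varieties of dimension $e-1$, each of degree $O_{d,\delta}(\deg V)$.
\end{claim}

\begin{poc}
Apply Proposition~\ref{prop:cover} to $\pi_V(A\cap V)\subseteq[N]^e$ with $\eta=\delta$. This set is covered by the zero sets of $O_d(y^e(\log N)^{2e+1})$ nonzero integer polynomials $G$ of degree $O_{d,\delta}(1)$. By the choice of $\pi_V$, no $G\circ\pi_V$ vanishes identically on $V$. Now use Lemma~\ref{lem:degree}(1).
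\end{poc}

\begin{claim}\label{claim:high}
Every variety $V$ of dimension $e>k$ is poor.
\end{claim}

\begin{poc}
Let $S=\pi_V(A\cap V)$ and $K'=\frac12\delta^e(\rho/2)^{e+1}$. We have $Kp^k\le K'p^e$ for all but $O(1)$ primes. Replacing the sets $R_p$ by the empty set at those primes, we see that $S\times\{0\}\subseteq\Z^{e+1}$ is $(K',e,\rho/2)$-sifted.

Suppose that $\omega(S)>D+2$. Then every polynomial of degree at most $D+2$ vanishing on $S\times\{0\}$ is divisible by $x_{e+1}$. Proposition~\ref{prop:hyper} with $F=x_{e+1}$ gives $1\le K'\delta^{-e}(\rho/2)^{-e-1}=1/2$, a contradiction. So $\omega(S)\le D+2\le y\log N$.
\end{poc}

Start with $V=\CC^d$, and apply these two claims in the dimensions $d,d-1,\dots,k+1$. We obtain a family $\mathcal V$ of distinct varieties of dimension $k$ that covers $A$. Each member has degree at most some $E=O_{d,\delta}(1)$, and
\[
|\mathcal V|\le y^{(k+1)+\dots+d}(\log N)^{O(1)}.
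\]
If $k=d$, this family is just $\{\CC^d\}$. Apply Claim~\ref{claim:poor} once more to every poor member of $\mathcal V$, and let $W_1,\dots,W_m$ be the resulting varieties. They have dimension $k-1$ and degree $O_{d,\delta}(1)$, and
\[
m\le y^{k+\dots+d}(\log N)^{O(1)}\le y^{2d^2}.
\]
Let $Z$ be the union of the rich members of $\mathcal V$. Then $A\subseteq Z\cup W_1\cup\dots\cup W_m$.

It remains to bound $\deg Z$. Put $\Delta_0=K\delta^{-k}\rho^{-k-1}$, and suppose that $\deg Z>\Delta_0$. Adding rich members one at a time, we find a union $Z'$ of some of them whose degree $\Delta$ satisfies
\[
\Delta_0<\Delta\le\Delta_0+E.
\]
In particular, $\Delta$ is bounded independently of $N$.

\begin{claim}\label{claim:rich}
A rational polynomial $G$ of degree at most $D+2\Delta$ that vanishes on $A\cap Z'$ vanishes on all of $Z'$.
\end{claim}

\begin{poc}
Suppose that $G$ does not vanish identically on one of the rich varieties $V$ making up $Z'$. By Lemma~\ref{lem:degree}(1), the set $A\cap V$ lies in an algebraic set $W$ of dimension at most $k-1$ and degree at most $E(D+2\Delta)\le y\log N$. The closure of $\pi_V(W)$ is a proper algebraic subset of $\CC^k$. By Lemma~\ref{lem:degree}(2) and (3), a nonzero polynomial of degree at most $y\log N$ vanishes on it. This contradicts the richness of $V$.
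\end{poc}

Apply Lemma~\ref{lem:projection} to $Z'$ to obtain $\lambda$ and $F$, and let $B=\lambda(A\cap Z')$. This is a $(K,k,\rho)$-sifted set of integer zeros of $F$ in $[0,d\Delta^2N]^{k+1}$. Let $G$ be a rational polynomial of degree at most $D+2\Delta$ vanishing on $B$. By Claim~\ref{claim:rich}, the polynomial $G\circ\lambda$ vanishes on $Z'$. So $G$ vanishes on the zero set of $F$, and is divisible by $F$ because $F$ is squarefree. Proposition~\ref{prop:hyper} now gives $\Delta\le\Delta_0$, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Let $\delta=\eps/(2d^2)$. Take $R_p=A_p$ for $\log N\le p\le y$, and $R_p=\emptyset$ for $p<\log N$. Choose $\rho<1$ so close to $1$ that $\lfloor K\delta^{-k}\rho^{-k-1}\rfloor=\lfloor K\delta^{-k}\rfloor$. The primes below $\log N$ have total weight $O(\log\log N)$, so every point of $A$ satisfies \eqref{eq:sifted} when $N$ is large. Since $\deg Z$ is an integer, Theorem~\ref{thm:main} gives the result.
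\end{proof}

\section{Additive structure: proof of Theorems~\ref{thm:additive} and~\ref{thm:GAP}}\label{sec:additive}

Both proofs apply Theorem~\ref{thm:sieve} to a sumset, and then use the following consequence of the zero estimate.

\begin{lemma}\label{lem:sumset}
Every nonempty finite set $A\subseteq\Z^d$ has a projection $\pi$, of some rank $j$, with $|\pi(A)|\le\omega(dA)^j$.
\end{lemma}

\begin{proof}
We may translate $A$ so that it contains $0$. Let $H$ be given by Lemma~\ref{lem:zero} with $D=\omega(dA)\ge1$. The group $\Z^d/(H\cap\Z^d)$ is free, of some rank $j\ge d-\dim H\ge1$. Let $\pi$ be the quotient map. Two integer points have the same image exactly when they lie in the same coset of $H$. Hence $|\pi(A)|\le D^{d-\dim H}\le D^j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:additive}]
Note that $dA\subseteq[dN]^d$. In case (1), Corollary~\ref{cor:dense} gives $\omega(dA)\ll N^{\alpha^{1/d}}$.

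In case (2), the set $(dA)_p$ lies on at most $d(\alpha p+C)$ parallel hyperplanes, so $\omega((dA)_p)\le d(\alpha p+C)$. Apply \eqref{eq:sieve2} to $dA$ with the primes up to $Y=C_1N^{d^2\alpha}$. The denominator is at least
\[
\frac{\log Y}{d\alpha}-d\log(dN)-O(1),
\]
which exceeds $1$ when $C_1$ is large. Hence $\omega(dA)\ll N^{d^2\alpha}$. In both cases, Lemma~\ref{lem:sumset} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:GAP}]
Let $h=\lfloor y^{1-\theta-\eps}\rfloor$ and $S=(dh)A\subseteq[dhN]^d$. For each prime $p\in[y,2y]$, the set $S_p$ lies on at most $dh(2y)^\theta$ parallel hyperplanes. Therefore
\[
\sum_{y\le p\le2y}\frac{\log p}{\omega(S_p)}\gg\frac{y^{1-\theta}}{h}\ge y^\eps\ge(\log N)^2,
\]
while $d\log(dhN)\ll\log N$. By \eqref{eq:sieve2}, we have $\omega(S)\ll hy^\theta$. Lemma~\ref{lem:sumset}, applied to $hA$, gives a projection $\pi$ of some rank $j$ with
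\[
|h\,\pi(A)|\ll(hy^\theta)^j.
\]
The right side is $h^{O(1)}$. So Lemma~\ref{lem:NV}, applied to a translate of $\pi(A)$, gives a GAP $Q\supseteq\pi(A)$ of rank $r=O(1)$ with
\[
|Q|\ll h^{j-r}y^{j\theta}\ll y^{j\theta-(r-j)(1-\theta-\eps)}.
\]
There are boundedly many possible pairs $(j,r)$, and $|Q|\ge1$. For large $N$ the last exponent is therefore nonnegative, which is the stated upper bound on $r$. If $r\ge j$, we are done.

If $r<j$, then $\pi(A)$ lies in a rational affine hyperplane, so some projection of rank one is constant on $A$. The conclusion holds for that projection, with $j=r=1$ and with $Q$ a single point.
\end{proof}

\end{document}
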